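\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\P{\mathbb P}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\O{\mathcal O}\def\cX{\mathcal X}\def\fA{\mathfrak A}\def\fB{\mathfrak B}

\begin{document}

\title[Calabi--Yau hypersurfaces over $\C(t)$]{Dense rational points on Calabi--Yau hypersurfaces over $\C(t)$: the sharp height bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 14J32, 14J70}
\keywords{Calabi--Yau hypersurface, function field, Zariski density, normal bundle, degeneration}

\begin{abstract}
Let $X\subset\P^n$, $n\geq3$, be a hypersurface of degree $n+1$ over $\C(t)$ whose coefficients are very general polynomials of degree $h\geq1$. We prove that the rational points of $X$ are Zariski dense if and only if $h\leq n-1$. In the same range, a positive proportion of the hypersurfaces with coefficients in $\Z[t]$ have dense $\overline\Q(t)$-points. For $h\geq n$ the very general $X$ has no rational point, but we show that those which have one are Zariski dense in the parameter space.
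\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Setup}
Fix $n\geq3$ and $h\geq1$. Let $M$ be the space of polynomials $F(t,x)$ that are homogeneous of degree $n+1$ in $x_0,\dots,x_n$ and of degree at most $h$ in $t$. A general $F\in M$ defines a Calabi--Yau hypersurface over $\C(t)$, said to be of \emph{height} $h$. Its rational points are the sections of
\[X_F\to\P^1,\]
where $X_F\subset\P^1\times\P^n$ is the hypersurface of bidegree $(h,n+1)$ given by $F$. They are Zariski dense exactly when the union of the sections is Zariski dense in $X_F$.

When $X_F$ is smooth its canonical bundle is $\O(h-2,0)$. So the normal bundle $N$ of any section has rank $n-1$ and degree $-h$, and
\[\chi(N)=n-1-h\]
whatever the degree of the section in $\P^n$. Since $\deg N<0$, no single family of sections covers $X_F$. Nor does a very general $F$ come with a group law or an elliptic fibration that would produce new points from old ones. Still, the value of $\chi(N)$ suggests that there are infinitely many families of sections when $h\leq n-1$. The problem is to decide for which heights they are dense.

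\subsection*{Known results}
Over the function field of a complex curve, rational points are dense on smooth Fano hypersurfaces by \cite{KMM} and \cite{GHS}. For Calabi--Yau varieties, Campana \cite{Ca} raised the question of density after a finite extension. Hassett and Tschinkel \cite{HT} gave the first non-isotrivial K3 surfaces of geometric Picard number one with dense rational points. These include the very general pencil of quartics, which is our case $n=3$, $h=1$. Coskun and Starr extended this to $h=1$ and all $n$ \cite[Theorem 12]{HT}. Their argument glues a curve in a fibre to a constant section, using the fact that in a pencil the constant sections fill a divisor. Height two, where $X_F$ is itself Calabi--Yau, was reached by Li \cite{Li}, whose main case is that of K3-fibred threefolds.

We know of no density result for very general hypersurfaces of height $h\geq3$, where $X_F$ has Kodaira dimension one. Also, as pointed out in \cite[Remark 11]{HT}, the method of that paper needs an uncountable field of constants. In the negative direction, Lang's form $\sum t^ix_i^{n+1}$, which has height $n$, has no nontrivial zero \cite{La}.

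\subsection*{New results}
We show that Lang's example marks the exact threshold. Call $F\in M$ \emph{generic} if its coefficients are algebraically independent over $\Q$. This excludes countably many hypersurfaces in $M$.

\begin{thm}\label{main}
Let $n\geq3$ and $h\geq1$.

(i) If $h\leq n-1$ and $F$ is generic, the sections of $X_F$ are Zariski dense in $X_F$.

(ii) If $h\geq n$ and $F$ is generic, $X_F$ has no section. However, $M$ contains irreducible subvarieties of codimension $h-n+1$, with Zariski dense union, all of whose members have a section.
\end{thm}

The first sentence of (ii) is a routine consequence of Lang's example. The substance lies in the two density statements. The next result removes the need for transcendental coefficients.

\begin{thm}\label{padic}
Let $n\geq3$ and $1\leq h\leq n-1$. There exist $F_*,G\in M(\Z)$ such that the following holds for all but finitely many primes $p$. If $F\in M(\Z_p)$ satisfies
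\[F\equiv F_*+pG\pmod{p^2}\]
and $X_F$ is smooth over $\Q_p$, then the sections defined over $\Q_p$ are Zariski dense in $X_F$.

Consequently, a positive proportion of the $F\in M(\Z)$, ordered by the size of their coefficients, define hypersurfaces with Zariski dense $\overline\Q(t)$-points.
\end{thm}

\subsection*{Methods}
We specialize $F$ so that $X_F$ contains a constant section $\sigma$ and $h$ nodal plane cubics meeting $\sigma$ in different fibres. To $\sigma$ we attach $h$ chains of rational curves, the $j$-th winding $m_j$ times around the $j$-th cubic. Things are arranged so that these tails modify the normal bundle of $\sigma$ into a trivial bundle. The $j$-th chain then imposes one linear condition $\rho_j+m_j\mu_j=0$ on the sections of this trivial bundle. As the integers $m_j$ vary, the first-order motions of $\sigma$ so obtained become Zariski dense in its normal bundle, and Theorem \ref{main} follows. For Theorem \ref{padic} we let the $m_j$ vary $p$-adically.

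Improving the normal bundle of a section by vertical tails is the technique of \cite{GHS}, and it was applied to K3 fibrations in \cite{HT}. Chains winding around a nodal fibre of an elliptic K3 surface appear in work of Bryan--Leung \cite{BL} and Chen \cite{Ch}. The $p$-adic interpolation of iterates is Skolem's method, as developed in \cite{BGT} and \cite{Po}; we prove the special case that we need.

For $h\geq n$ we say nothing about density after a finite extension of $\C(t)$.

\subsection*{Notation and conventions}
The ground field $k$ is arbitrary in \S\S\ref{def-sec}--\ref{loop-sec} unless specified. In \S\ref{cubic-sec} it is $\Q$. All nodes and their branches are rational over $k$. We write $S$ for the space of forms of degree $n+1$ on $\P^n$, and $F(j)\in S$ for the value of $F\in M$ at $t=j$. The universal hypersurface
\[\cX=\{(F,t,x):F(t,x)=0\}\subset M\times\P^1\times\P^n\]
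is a vector bundle over $\P^1\times\P^n$, hence irreducible and smooth over $\Z$. All deformations will take place in $\cX$, so that $F$ moves together with the curve.

\section{Unramified maps of nodal curves}\label{def-sec}

References for this section are \cite[\S2]{GHS}, \cite[\S2]{HT} and \cite[\S4]{BHT}. Let $f:\Gamma\to W$ be an unramified map from a nodal curve to a smooth variety. \'Etale locally $f$ is a regular embedding, so it has a normal bundle $N_f$. There is an exact sequence
\[f^*T_W\to N_f\xrightarrow{\ \tau\ }\bigoplus_{q\text{ node}}T^1_q\to0,\]
where $T^1_q\simeq k$ is the space of first-order smoothings of $q$. We use the following standard facts.

(D1) On the fibre of $N_f$ at a node $q$, the kernel of $\tau$ is $T_{f(q)}W$ modulo the tangent lines of the two branches. If $B$ is one branch, its normal bundle $N_B$ is the subsheaf of $N_f|_B$ defined by $\tau=0$. Conversely, $N_f|_B$ consists of the normal fields on $B$ with at worst a simple pole at $q$ in the direction of the other branch.

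(D2) Liftings of $(\Gamma,f)$ across a small extension of Artin rings exist locally, have no automorphisms, and form a torsor under $N_f$. So if $H^1(N_f)=0$ and $h^0(N_f)<\infty$, the deformation space is smooth with tangent space $H^0(N_f)$. The locus in it where a node $q$ persists is given by one equation, whose differential is the component of $\tau$ at $q$.

The first sentence of (D2) is local on $\Gamma$, and it remains true when $W$ is smooth over $\Z_p$ and $f$ is given over $\F_p$. Hence, by Schlessinger's criterion \cite{Sc}, (D2) applies to formal deformations over $\Z_p$, even if $\Gamma$ has infinitely many components. This is needed only for Theorem \ref{padic}.

A \emph{chain} is a finite or infinite sequence of copies of $\P^1$, called \emph{links}, with the point $\infty$ of each link glued to the point $0$ of the next. Suppose a vector bundle on a chain is trivial on every link. The normalization sequence shows that it has $H^1=0$, and that $H^0$ maps isomorphically to each fibre.

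\section{Loops and chains}\label{loop-sec}

In this section we give a density criterion for rational curves in a smooth irreducible variety $W$.

By a \emph{loop} we mean a complete irreducible rational curve $C\subset W$, whose only singularity is one node $q$, such that $N_{C/W}$ is an extension of a trivial bundle by a trivial bundle. Let $\nu:\P^1\to C$ be the normalization, with a coordinate $z$ such that $\nu(0)=\nu(\infty)=q$. Then $\nu^*N_{C/W}$ is trivial, so
\[\Lambda=H^0(\nu^*N_{C/W})\]
maps isomorphically to each fibre. Define the monodromy $U\in GL(\Lambda)$ by the equality $(Uw)(0)=w(\infty)$ in $N_{C/W}|_q$. It is the identity on the trivial subbundle and on the trivial quotient, so $(U-1)^2=0$. Define linear forms on $\Lambda$ by
\[\alpha(w)=\tau(w(0)),\qquad \lambda(w)=\tau(w(\infty))-\tau(w(0)).\]
Then $\lambda=\alpha\circ(U-1)$, and therefore
\begin{equation}\label{power}
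\alpha\circ U^i=\alpha+i\lambda\qquad(i\in\Z).
\end{equation}

Now let $\sigma\simeq\P^1$ be a curve in $W$ and $o_1,\dots,o_h$ distinct points on it. Let $C_1,\dots,C_h$ be loops, with data $\nu_j,\Lambda_j,U_j,\alpha_j,\lambda_j$, such that $\nu_j(1)=o_j$ and $C_j$ is not tangent to $\sigma$ there. Let $e_j\in\Lambda_j$ be the section whose value at $1$ is the image of a chosen nonzero tangent vector to $\sigma$. Write $N_\sigma=N_{\sigma/W}$. Let $N^+\supset N_\sigma$ be the bundle of normal fields with at worst a simple pole at each $o_j$ in the direction of $C_j$, and set
\[A=H^0(N^+).\]

\begin{defn}\label{good}
The configuration $(\sigma,C_1,\dots,C_h)$ is \emph{good} if:

(a) $H^1(N_\sigma)=0$ and $N^+$ is trivial;

(b) $\alpha_j(e_j)\neq0$ for all $j$;

(c) there are $v_0\in H^0(N_\sigma)$ and $w_j\in\Lambda_j$ such that, for all $j$, we have $\alpha_j(w_j)=0$ and $\lambda_j(w_j)\neq0$, and $v_0(o_j)$, $w_j(1)$ are images of the same vector of $T_{o_j}W$.
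\end{defn}

For a vector $m=(m_1,\dots,m_h)$ of positive integers, form a curve $\Gamma_m$ by attaching $h$ chains to $\sigma$. The $j$-th chain has $m_j$ links, and the point $1$ of its first link is glued to $o_j$. Mapping each of its links by $\nu_j$ gives an unramified map
\[f_m:\Gamma_m\to W.\]
We define $f_\infty$ in the same way, using chains with links $1,2,3,\dots$.

\begin{lem}\label{chain-lem}
For a good configuration there are linear maps $\theta_j:A\to\Lambda_j$ with the following properties, where $\rho_j=\alpha_j\theta_j$ and $\mu_j=\lambda_j\theta_j$.

(i) $H^1(N_{f_\infty})=0$, and restriction to $\sigma$ identifies $H^0(N_{f_\infty})$ with $A$. On the $j$-th chain, the section corresponding to $v\in A$ equals $U_j^{i-1}\theta_j(v)$ on link $i$, for $i\geq2$. Its image under $\tau$ at the node following link $i$ is $\rho_j(v)+i\mu_j(v)$, for $i\geq1$.

(ii) The $\rho_j$ are linearly independent, their common kernel is $H^0(N_\sigma)$, and $\mu_j(v_0)\neq0$.

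(iii) For each $m$ there is an exact sequence
\[0\to H^0(N_{f_m})\to A\xrightarrow{\ (\rho_j+m_j\mu_j)_j\ }k^h\to H^1(N_{f_m})\to0.\]
\end{lem}

\begin{proof}
Consider one chain and drop the index $j$. Near a node joining two links, $f_\infty$ is \'etale onto $C$, so $N_{f_\infty}$ is the pullback of $N_{C/W}$ there. In particular it is the trivial bundle $\nu^*N_{C/W}$ on every link but the first.

By (D1), on the first link it is obtained from $\nu^*N_{C/W}$ by imposing $\tau=0$ at the free end $z=0$ and allowing a pole at $z=1$ in the direction $e$. This bundle has degree $0$, and its sections are
\begin{equation}\label{first}
w+r\,\frac z{z-1}\,e,\qquad w\in\Lambda,\quad\alpha(w)=0,\quad r\in k.
\end{equation}
Suppose such a section vanishes in the fibre of $N_{f_\infty}$ at $o$. Then $r=0$ and $w(1)$ is a multiple of $e(1)$, again by (D1). So $w$ is a multiple of $e$, and $w=0$ by (b). A bundle of degree $0$ on $\P^1$ with no nonzero section vanishing at a given point is trivial. Thus $N_{f_\infty}$ is trivial on all links, and it has the same cohomology as its restriction $N^+$ to $\sigma$.

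Given $v\in A$, write its extension to the first link in the form \eqref{first} and put $\theta(v)=w+re$. The value of \eqref{first} at $\infty$ is $\theta(v)(\infty)$. So the extension to link $i\geq2$ is $U^{i-1}\theta(v)$, and the value of $\tau$ at the end of link $i\geq1$ is $\alpha U^i\theta(v)$. With \eqref{power} this proves (i).

We have $\rho(v)=r\alpha(e)$. This vanishes exactly when $\tau$ vanishes at $o$, that is, when $v$ has no pole at $o$. So the common kernel of the $\rho_j$ is $H^0(N_\sigma)$, which has codimension $h$ in $A$ because $H^1(N_\sigma)=0$. By (c), the extension of $v_0$ to the first link of the $j$-th chain is $w_j$, so $\theta_j(v_0)=w_j$. This proves (ii).

Finally, $N_{f_\infty}|_{\Gamma_m}$ also has $H^0=A$ and $H^1=0$. By (D1), $N_{f_m}$ is its subsheaf defined by $\tau=0$ at the far ends of the $h$ chains. This gives (iii).
\end{proof}

Now take $k=\C$. For any $m\in\C^h$ put
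\[A_m=\bigcap_j\ker(\rho_j+m_j\mu_j)\subset A.\]
Let $\Omega\subset\C^h$ be any Zariski open neighbourhood of $0$ on which these $h$ forms are independent, and let $\Omega^+$ be its set of points with positive integer coordinates. For $m\in\Omega^+$ the deformation space of $f_m$ is a smooth analytic germ $D_m$ with tangent space $A_m$. Each curve parametrized by $D_m$ has one irreducible component whose limit contains $\sigma$. We call it the \emph{main component}.

\begin{prop}\label{dense-prop}
For a good configuration, no Zariski closed subset $Z\neq W$ contains the images of all the main components parametrized by all the $D_m$, $m\in\Omega^+$.
\end{prop}

\begin{proof}
The spaces $A_m$, $m\in\Omega$, form a vector bundle over $\Omega$. The image of its total space in $A$ contains
\[\{v:\ \mu_j(v)\neq0\text{ for all }j,\ \ (-\rho_j(v)/\mu_j(v))_j\in\Omega\}.\]
This set is Zariski open, and it contains $v_0$ by Lemma \ref{chain-lem}(ii). As $\Omega^+$ is Zariski dense in $\Omega$, it follows that $\bigcup_{m\in\Omega^+}A_m$ is Zariski dense in $A$.

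Suppose $Z$ exists. Choose a nonzero regular function $\varphi$ vanishing on $Z$, on an affine open set meeting $\sigma$. Let $d$ be its order of vanishing along $\sigma$. At a general point $s\in\sigma$ its leading term is a nonzero form $\varphi_d$ of degree $d$ on $N_\sigma|_s$.

Let $m\in\Omega^+$ and $v\in A_m$. Take an arc in $D_m$ with tangent vector $v$, and a holomorphically varying point $s(\varepsilon)$ on the image of the main component, with $s(0)=s$. Its velocity has normal component $v(s)$. Hence
\[0=\varphi(s(\varepsilon))=\varepsilon^d\varphi_d(v(s))+O(\varepsilon^{d+1}),\]
so $\varphi_d(v(s))=0$. Since $N^+$ is trivial, $v\mapsto v(s)$ is an isomorphism $A\to N_\sigma|_s$. Thus $\varphi_d$ vanishes on a Zariski dense set, a contradiction.
\end{proof}

\section{Cubics and sections on some hypersurfaces}\label{cubic-sec}

We now build a good configuration in $\cX$. Let $o=(1:0:\dots:0)$ and $T=T_o\P^n$, and let $S_o\subset S$ consist of the forms vanishing at $o$. Differentials at $o$ are taken in the chart $x_0=1$.

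\begin{lem}\label{cubic-lem}
Let $u\in T$ and $a\in T^*$ be nonzero, with $a(u)=0$. There exist a form $Q\in S_o$ with differential $a$ at $o$, and a nodal plane cubic $C\subset\{Q=0\}$ with $\nu(1)=o$ and tangent direction $u$ there, such that:

(i) the map $dQ:N_{C/\P^n}\to\O_C(n+1)$ is surjective, with kernel $\O_C^{n-2}$;

(ii) for each $g\in S_o$ there is a unique $\eta_g\in H^0(\nu^*N_{C/\P^n})$ with $dQ(\eta_g)=-g$ and $\eta_g(1)=0$, and the linear map
\[S_o\to k^2,\qquad g\mapsto\big(\tau(\eta_g(0)),\ \tau(\eta_g(\infty))\big)\]
is surjective.
\end{lem}

\begin{proof}
Let $C$ be given by $c(x_0,x_1,x_2)=x_3=\dots=x_n=0$, where $c$ is a nodal cubic, with node $q$. Choose linear forms $\ell_3,\dots,\ell_n$, no two of which have a common zero on $C$, and none of which vanishes on all of $C$. Choose a cubic form $b$ that is nonzero at $q$ and at the zeros of the $\ell_i$ on $C$. Set $\ell=\ell_3\cdots\ell_n$ and
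\[Q=\ell c-b\sum_{i=3}^n\frac\ell{\ell_i}\,x_i .\]
The equations of $C$ identify $N_{C/\P^n}$ with $\O_C(3)\oplus\O_C(1)^{n-2}$. In these terms $\tau$ is the value of the first component at $q$, and
\[dQ=(\ell;\,-b\ell/\ell_3,\dots,-b\ell/\ell_n).\]
This vanishes nowhere on $C$. Its kernel contains the sections
\[\kappa_i=(b;\,0,\dots,0,\ell_i,0,\dots,0),\qquad i=3,\dots,n.\]
They are independent at every point of $C$, because at most one $\ell_i$ vanishes there, and if one does then $b$ does not. This proves (i). Note that $\tau(\kappa_3(q))=b(q)\neq0$; here we use $n\geq3$.

By (i), $Q$ has nonzero differential at $\nu(1)$. After a linear change of coordinates and a rescaling of $Q$, we may therefore assume that the point $\nu(1)$, the tangent direction and the differential are $o$, $u$ and $a$.

The existence and uniqueness of $\eta_g$ follow from (i), since $H^1(\O_{\P^1}(-1))=H^0(\O_{\P^1}(-1))=0$. As $\nu^*N_{C/\P^n}=\O(9)\oplus\O(3)^{n-2}$, for any $\beta,\beta'\in k$ it has a section $\eta$ with
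\[\eta(0)=\beta\kappa_3(q),\qquad\eta(\infty)=\beta'\kappa_3(q),\qquad\eta(1)=0.\]
Then $dQ(\eta)$ vanishes at $0$, $\infty$ and $1$. So it descends to a section of $\O_C(n+1)$ vanishing at $o$. Since $C$ is a plane curve, this section is the restriction of a form $-g$ with $g\in S_o$. Then $\eta=\eta_g$, and (ii) follows.
\end{proof}

\begin{prop}\label{config-prop}
For all $n\geq3$ and $h\geq1$ there are $F_*\in M(\Z)$ and a good configuration in $\cX$, defined over $\Q$, with the following properties. The curve $\sigma$ is $\{F_*\}\times\P^1\times\{o\}$, and $C_j$ is a plane cubic in the fibre of $X_{F_*}$ over $t=j$. The natural map $H^0(N_\sigma)\to M$ has maximal rank. The section $v_0$ of Definition \ref{good}(c) is a constant vector field in the direction of some $G\in M(\Z)$.
\end{prop}

\begin{proof}
Fix $0\neq u\in T$. Choose nonzero $a_1,\dots,a_h\in u^\perp\subset T^*$ spanning a subspace of dimension $\min(h,n-1)$. Let $(Q_j,C_j)$ be given by Lemma \ref{cubic-lem} for $(u,a_j)$, and write $\eta_{j,g}$ for the sections in part (ii) of that lemma. Put $P(t)=\prod_{j=1}^h(t-j)$, and let $L_j(t)$ be the polynomials of degree $h-1$ with $L_j(i)=\delta_{ij}$ for $1\leq i,j\leq h$. Set
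\[F_*=P(t)Q_0+\sum_{j=1}^hL_j(t)Q_j,\]
where $Q_0\in S_o$ is general. In particular its differential $a_0$ at $o$ satisfies $a_0(u)\neq0$. Then $X_{F_*}$ contains $\P^1\times\{o\}$, and $F_*(j)=Q_j$. We place $C_j$ in the fibre over $t=j$.

\emph{The section.} Put $a(t)=P(t)a_0+\sum L_j(t)a_j$. The bundle $N_\sigma$ is the kernel of
\[(M\oplus T)\otimes\O_{\P^1}\to\O_{\P^1}(h),\qquad(G,\xi)\mapsto G(t,o)+a(t)(\xi).\]
This map is surjective on global sections. So $N_\sigma$ has degree $-h$ and $H^1(N_\sigma)=0$.

The projection $H^0(N_\sigma)\to M$ has the same kernel and cokernel as the map $a(t):T\to H^0(\O(h))$. Since $P,L_1,\dots,L_h$ is a basis of $H^0(\O(h))$, the rank of the latter is the dimension of the span of $a_0,\dots,a_h$. This is $\min(h+1,n)$, so both maps have maximal rank.

The bundle $N^+$ has degree $0$. A section of it vanishing at $t=\infty$ is a rational function with values in $M\oplus T$, necessarily of the form $\big(0,\sum r_ju/(t-j)\big)$, and it satisfies
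\[a_0(u)\sum_jr_j\frac{P(t)}{t-j}=0.\]
Setting $t=j$ gives $r_j=0$. Hence $N^+$ is trivial and (a) holds.

\emph{The loops.} The bundle $N_{C_j/\cX}$ is the kernel of
\begin{gather*}
(M\oplus k)\otimes\O_{C_j}\oplus N_{C_j/\P^n}\to\O_{C_j}(n+1),\\
(G,s,\eta)\mapsto G(j)+s\,\partial_tF_*(j)+dQ_j(\eta).
\end{gather*}
By Lemma \ref{cubic-lem}(i) it is an extension of $(M\oplus k)\otimes\O_{C_j}$ by $\O_{C_j}^{n-2}$. So $C_j$ is a loop. The map $\tau$ depends only on the component $\eta$.

The tangent vector $\partial_t$ of $\sigma$ gives $e_j=(0,1,\eta_{j,g})$, where
\[g=\partial_tF_*(j)=P'(j)Q_0+\sum_iL_i'(j)Q_i\in S_o.\]
Since $P'(j)\neq0$, Lemma \ref{cubic-lem}(ii) shows that $\alpha_j(e_j)=\tau(\eta_{j,g}(0))$ is a nonconstant affine function of $Q_0$. As $Q_0$ is general, (b) holds.

By the same lemma we may choose $g_j\in S_o$ with $\tau(\eta_{j,g_j}(0))=0$ and $\tau(\eta_{j,g_j}(\infty))\neq0$. Then (c) holds with
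\[G=\sum_jL_j(t)g_j,\qquad v_0=(G,0),\qquad w_j=(G,0,\eta_{j,g_j}).\]

All choices can be made over $\Q$. Scalar multiplication on $M$ is an automorphism of $\cX$, and (c) is unaffected by rescaling $v_0$ and the $w_j$ together. So we may clear the denominators of $F_*$ and $G$.
\end{proof}

\section{Conclusions}

\begin{proof}[Proof of Theorem \ref{main}]
We use the configuration of Proposition \ref{config-prop}, over $\C$. A deformation of $f_m$ is a connected complete curve, so it lies over a single point $F$ of the affine space $M$. It has degree one over $\P^1$, so its main component is a section of $X_F$.

Let $\Omega$ be the set of $m\in\C^h$ for which the forms $\rho_j+m_j\mu_j$ are independent and the projection $A_m\to M$ has maximal rank. It is Zariski open, and it contains $0$ because $A_0=H^0(N_\sigma)$. For $m\in\Omega^+$ we have
\[\dim D_m=\dim A-h=\dim M+n-1-h,\]
and the map $D_m\to M$ has differential $A_m\to M$. So this map is a submersion if $h\leq n-1$ and an immersion if $h\geq n$.

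\underline{Case $h\leq n-1$.} Suppose the sections of $X_F$ are not dense for some generic $F$. The closure of their union is invariant under $\mathrm{Aut}(\C/\Q(F))$, so it is defined over $\Q(F)$. It is therefore the fibre over $F$ of a closed subset $Z\neq\cX$ defined over $\Q$. Any two generic points of $M$ are conjugate under $\mathrm{Aut}(\C)$, so $Z$ contains all sections of $X_{F'}$ for every generic $F'$.

Since $D_m\to M$ is a submersion, the points of $D_m$ lying over generic points of $M$ are dense in $D_m$. By continuity $Z$ contains all the main components parametrized by $D_m$, for every $m\in\Omega^+$. This contradicts Proposition \ref{dense-prop}.

\underline{Case $h\geq n$.} For each $d$, consider the set of $F\in M$ having a nontrivial zero in polynomials of degree at most $d$. It is the projection of a closed subset of the product of $M$ with a projective space, so it is closed, and it is defined over $\Q$. It does not contain $\sum_{i=0}^nt^ix_i^{n+1}$, because the nonzero terms of this sum have different orders of vanishing at $t=0$. So it contains no generic $F$.

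For $m\in\Omega^+$, the germ $D_m$ lies on a unique component of the space of genus zero stable maps to $\cX$, and this component is proper over $M$. Let $Y_m\subset M$ be its image. As $D_m\to M$ is an immersion, $Y_m$ is an irreducible subvariety of codimension $h-n+1$. For every $F\in Y_m$, the variety $X_F$ contains a curve of degree one over $\P^1$, hence a section. If the $Y_m$ were all contained in a proper closed subset of $M$, its preimage in $\cX$ would contradict Proposition \ref{dense-prop}.
\end{proof}

\begin{rem}
Shrink $\Omega$ so that no $\mu_j$ vanishes identically on $A_m$. For $v\in A_m$, the values of $\tau$ at the nodes of the $j$-th chain, including $o_j$, are nonzero multiples of $(i-m_j)\mu_j(v)$ for $0\leq i<m_j$. So a general deformation of $f_m$ smooths every node, and it is a section of degree $3(m_1+\dots+m_h)$ in $\P^n$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{padic}]
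Take $F_*$ and $G$ from Proposition \ref{config-prop}. For all but finitely many $p$, the configuration extends over $\Z_p$, its reduction is good with $v_0=(G,0)$, and $H^0(N_\sigma)\to M$ is surjective modulo $p$. Fix such a prime, with $p\geq5$, $p>h$ and $a_0(u)\in\Z_p^\times$. From now on $A$, $\Lambda_j$ and the linear maps of \S\ref{loop-sec} refer to the reduction modulo $p$.

Let $\fA$ be the formal deformation space over $\Z_p$ of the reduction of $f_\infty$. By (D2) and Lemma \ref{chain-lem}(i), it is the formal spectrum of a power series ring over $\Z_p$, with tangent space $A$. We centre coordinates at the $\Z_p$-point given by $f_\infty$ itself. A point $v\in\fA(\Z_p)$ then has coordinates divisible by $p$, and we write $\bar v\in A$ for $v/p$ modulo $p$. Let $\delta_{j,i}$ be the equation for the persistence of the node following link $i$ of the $j$-th chain. It vanishes at the origin, and modulo $p$ its differential is $\rho_j+i\mu_j$.

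Similarly, let $\fB_j$ be the deformation space of the chain with links indexed by all of $\Z$, each mapped by $\nu_j$. It is smooth, and restriction to link $1$ identifies its tangent space with $\Lambda_j$. We centre it at the given chain over $\Z_p$ and define $\bar w\in\Lambda_j$ for $w\in\fB_j(\Z_p)$ as above. Renumbering link $i+1$ as link $i$ defines an automorphism $\Phi$ of $\fB_j$. It fixes the origin, and its differential modulo $p$ is $U_j$. Let $\delta$ be the equation of the node following link $0$; its differential modulo $p$ is $\alpha_j$. The node following link $i$ then has equation $\delta\circ\Phi^i$.

\smallskip
\underline{Step 1.} \emph{Let $w\in\fB_j(\Z_p)$ satisfy $\alpha_j(\bar w)=0$ and $\lambda_j(\bar w)\neq0$. For every $d$ there are arbitrarily large multiples $i$ of $p$ with $\delta(\Phi^iw)\equiv0\pmod{p^d}$.}

Using its Jordan form, lift $U_j$ to a matrix $U=1+D$ over $\Z_p$ with $D^2=0$. The rescaled map $\Psi(y)=\Phi(py)/p$ is given by power series over $\Z_p$ whose coefficients tend to zero. It satisfies $\Psi\equiv U+pB\pmod{p^2}$, where $B$ is a polynomial map of degree at most $2$. Hence
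\[\Psi^p(y)\equiv U^py+p\sum_{i=0}^{p-1}U^{p-1-i}B(U^iy)\pmod{p^2}.\]
As $U^i=1+iD$, the summand is a polynomial in $i$ of degree at most $3<p-1$. So the sum vanishes modulo $p$. This is the case $d=1$ of
\begin{equation}\label{iterate}
\Psi^{p^d}\equiv1+p^dD\pmod{p^{d+1}}\qquad(d\geq1).
\end{equation}
For the inductive step write $\Theta=\Psi^{p^d}=1+p^dE$ with $E\equiv D\pmod p$. Then $\Theta^iy\equiv y+ip^dDy\pmod{p^{d+1}}$. Since $D^2=0$, it follows that $E(\Theta^iy)\equiv E(y)\pmod{p^{d+1}}$. Therefore
\[\Theta^py=y+p^d\sum_{i=0}^{p-1}E(\Theta^iy)\equiv y+p^{d+1}Dy\pmod{p^{d+2}},\]
which proves \eqref{iterate}.

Put $\psi(i)=\delta(\Phi^iw)/p$. We have $\delta(py)/p\equiv\alpha_j(y)\pmod p$ as power series, and $\alpha_jDU^i\equiv\lambda_j\pmod p$. So \eqref{iterate} gives
\[\psi(i+p^d)\equiv\psi(i)+p^d\lambda_j(\bar w)\pmod{p^{d+1}}\qquad(d\geq1).\]
Also $\psi(0)\equiv0\pmod p$. Starting from $i=0$ and adding suitable multiples of $p,p^2,\dots,p^{d-1}$ in turn, we reach $\psi(i)\equiv0\pmod{p^d}$. We may then add any positive multiple of $p^d$ to $i$.

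\smallskip
\underline{Step 2.} \emph{Let $v\in\fA(\Z_p)$ satisfy $\bar v=v_0$. For every $j$ and $d\geq2$ there is a positive multiple $m_j$ of $p$ with $\delta_{j,m_j}(v)\equiv0\pmod{p^d}$.}

Let $R_d$ be the open subset of the $j$-th chain obtained by deleting the links numbered $\leq d$. It is also an open subset of the doubly infinite chain. We claim that there is $w\in\fB_j(\Z_p)$ with $\bar w=\theta_j(v_0)$ such that the deformations $v$ and $w$ agree on $R_d$ modulo $p^d$.

For $d=2$, any $w$ with $\bar w=\theta_j(v_0)$ will do. Indeed, modulo $p^2$ each of $v$ and $w$ differs from the origin by a section of the normal bundle, and these sections agree on the links $\geq2$ by Lemma \ref{chain-lem}(i). Now suppose the claim holds for $d$. Modulo $p^{d+1}$ the two deformations of $R_d$ differ by a section of the normal bundle over $R_d$, by (D2). The links $\geq d+2$ lie entirely in $R_d$, so on them this section agrees with a global section over the doubly infinite chain. Changing $w$ by $p^d$ times a lift of the corresponding tangent vector makes the deformations agree on $R_{d+1}$ modulo $p^{d+1}$, and does not alter $\bar w$. The claim follows.

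By Lemma \ref{chain-lem}(ii) we have $\alpha_j(\bar w)=\rho_j(v_0)=0$ and $\lambda_j(\bar w)=\mu_j(v_0)\neq0$. Step 1 yields a multiple $m_j>d$ of $p$ such that the node following link $m_j$ persists in $w$ modulo $p^d$. This node lies in $R_d$, so it also persists in $v$ modulo $p^d$.

\smallskip
\underline{Step 3.} Let $F\equiv F_*+pG\pmod{p^2}$, and let
\[V=\{(t_0,x)\in X_F(\Z_p):\ t_0\in\Z_p,\ \ t_0\not\equiv1,\dots,h\ (\mathrm{mod}\ p),\ \ x\equiv o\ (\mathrm{mod}\ p^2)\}.\]
For $t_0$ as in this definition we have $F(t_0,o)\equiv0\pmod{p^2}$ and $a(t_0)\not\equiv0\pmod p$. So $V$ is a nonempty open subset of $X_F(\Q_p)$, by Hensel's lemma. We show that every $(t_0,x)\in V$ is a $p$-adic limit of points on sections defined over $\Q_p$.

A deformation of $f_\infty$ has exactly one point over $t=t_0$. This defines a morphism from $\fA$ to the formal completion of $\cX\cap\{t=t_0\}$ at the reduction of $(F_*,t_0,o)$. Its differential is the evaluation map $A\to N_\sigma|_{t_0}$, which is bijective because $N^+$ is trivial. So the morphism is an isomorphism. The point $(F,t_0,x)$ thus corresponds to some $v\in\fA(\Z_p)$ lying over $F$, and the congruences on $F$ and $x$ say that $\bar v=v_0$.

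Fix $d\geq2$ and choose $m=(m_j)$ by Step 2. As $p$ divides $m_j$, the differential of $\delta_{j,m_j}$ modulo $p$ is $\rho_j$. The $\rho_j$ are independent, and their common kernel $H^0(N_\sigma)$ surjects onto $M$ modulo $p$. Hence the functions $\delta_{j,m_j}$, together with the coordinates on $M$ centred at $F_*$, are part of a coordinate system on $\fA$. Replace the coordinates $\delta_{j,m_j}$ of $v$ by $0$ and keep the others. We get a point $v'\equiv v\pmod{p^d}$ over the same $F$, in which the $h$ chosen nodes persist exactly.

Cutting the chains at these nodes gives a formal deformation of $f_m$ inside $X_F$ over $\Z_p$. It is algebraizable by Grothendieck's existence theorem, since an ample bundle on $\P^1\times\P^n$ pulls back to an ample bundle on $\Gamma_m$. Its generic fibre has degree one over $\P^1$. The unique horizontal component is therefore a section defined over $\Q_p$, and its value at $t_0$ is congruent to $x$ modulo $p^d$.

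Since $d$ is arbitrary, $V$ lies in the Zariski closure of the sections defined over $\Q_p$. If $X_F$ is smooth over $\Q_p$ then it is geometrically irreducible, so the nonempty open set $V$ is Zariski dense in it. This proves the first assertion.

Finally, suppose in addition that $F\in M(\Z)$. The sections of a given degree are parametrized by a scheme of finite type over $\Q$, whose $\overline\Q$-points are Zariski dense. So the closure of the sections defined over $\overline\Q$ contains the sections defined over any extension field, and it equals $X_F$. The congruence class of $F_*+pG$ modulo $p^2$ has positive density in $M(\Z)$. The $F$ with $X_F$ singular lie in a proper closed subset of $M$, so they have density zero. This proves the second assertion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGT} J. Bell, D. Ghioca and T. Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.
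\bibitem{BHT} F. Bogomolov, B. Hassett and Yu. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157} (2011), 535--550; arXiv:0907.3527.
\bibitem{BL} J. Bryan and N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000), 371--410.
\bibitem{Ca} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.
\bibitem{Ch} X. Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. \textbf{324} (2002), 71--104.
\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.
\bibitem{HT} B. Hassett and Yu. Tschinkel, \emph{Potential density of rational points for K3 surfaces over function fields}, Amer. J. Math. \textbf{130} (2008), 1263--1278; arXiv:math/0604222.
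\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.
\bibitem{La} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.
\bibitem{Li} Z. Li, \emph{Sections of Calabi--Yau threefolds with K3 fibration}, Trans. Amer. Math. Soc. \textbf{366} (2014), 6313--6328; arXiv:1111.2545.
\bibitem{Po} B. Poonen, \emph{$p$-adic interpolation of iterates}, Bull. London Math. Soc. \textbf{46} (2014), 525--527.
\bibitem{Sc} M. Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968), 208--222.
\end{thebibliography}

\end{document}
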